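\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\ee}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\rr}{\mathbb R}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\sT}{\mathsf T}
\newcommand{\sU}{\mathsf U}
\newcommand{\rsc}{\rho_{\mathrm{sc}}}
\newcommand{\smin}{\sigma_{\min}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}

\title{Hard edge homogenization of Dyson Brownian motion\\ and the Spielman--Teng conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

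\begin{document}
\maketitle

\begin{abstract}
We prove a second order homogenization theorem for the Dyson Brownian motion of singular values. Up to an error $N^{-1-c}$ on the microscopic scale, the smallest particle depends on the initial data only through an explicit dilation.

We use this to compute the term of order $1/N$ in the law of the least singular value of a real $N\times N$ matrix with i.i.d.\ subgaussian entries. The entries may be discrete, and the expansion holds with a relative error down to exponentially small scales. For random signs it gives $\pp[\smin\le sN^{-1/2}]\le s+e^{-cN}$ for all $s\ge0$, which is the conjecture of Spielman and Teng with its exact constant. The same inequality holds whenever the fourth moment of the entries is less than $7/2$, and fails when it is greater than $7/2$.
\end{abstract}

\tableofcontents

\section{Introduction}

The sharpest comparisons between the local statistics of two random matrices come from running Dyson Brownian motion (DBM) on both with the same noise. The difference of the two flows solves a parabolic equation with random coefficients, and homogenization \cite{BEYY,LSY,Bou} expresses it as an explicit average of the initial data. Landon and Xian \cite{LX} extended this theory to the soft edges. They were motivated by a question of Berry--Esseen type. A matrix has order $N^2$ independent entries; do its extreme eigenvalues become universal at rate $N^{-1}$? They obtained the rate $N^{-1+\eps}$ for the top gap of a Wigner matrix with smooth entries, and showed that the fourth cumulant obstructs such a rate for the top eigenvalue itself. Their method has two limitations. An error $N^{-1+\eps}$ hides the term of order $N^{-1}$, and discrete entries are excluded.

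There is a well known problem in which both limitations matter. Let $M$ be a real $N\times N$ matrix with i.i.d.\ centered entries of variance one, and put
\[
\fs(M):=\sqrt N\,\smin(M),\qquad F(s):=1-e^{-s-s^2/2}.
\]
For Gaussian entries, Edelman \cite{Ed} proved that $\pp[\fs(M)\le s]$ converges to $F(s)$ and never exceeds $s$. In their 2002 ICM paper on smoothed analysis, Spielman and Teng \cite{ST} conjectured that for uniformly random signs there is an $\alpha<1$ such that
\begin{equation}\label{eq:ST}
\pp[\fs(M)\le s]\le s+\alpha^N\qquad\text{for all } s\ge0 .
\end{equation}
Rudelson and Vershynin \cite{RV08} proved \eqref{eq:ST} with $Cs$ in place of $s$. Tao and Vu \cite{TV} proved universality of $F$, which gives \eqref{eq:ST} with $N^{-c}$ in place of $\alpha^N$. Sah, Sahasrabudhe and Sawhney \cite{SSS} proved it with $(1+o(1))s$ in place of $s$. To our knowledge, \eqref{eq:ST} itself has remained open.

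A limit theorem cannot settle it. Since $F(s)=s-s^3/3+O(s^4)$, the limit law leaves a relative margin of only $s^2/3$. For $s\ll N^{-1/2}$ the truth of \eqref{eq:ST} is decided by the sign of a non-universal correction of relative size $1/N$. This correction has to be found for a discrete matrix, and on events of exponentially small probability.

We do three things in this paper.
\begin{enumerate}
\item[(i)] We carry the homogenization of DBM at the hard edge one order beyond the scale $N^{-1+\eps}$.
\item[(ii)] We find the $1/N$ term in the law of $\fs(M)$ for every subgaussian entry distribution. In particular the Berry--Esseen rate $O(N^{-1})$ holds at the hard edge, with no factor $N^\eps$ and no smoothness assumption.
\item[(iii)] We prove \eqref{eq:ST}.
\end{enumerate}

\subsection{Homogenization at the hard edge of DBM}

\begin{defn}
Fix $B_0>0$. A real random matrix is admissible if its entries are independent, centered, of variance one, and satisfy $\ee\exp(M_{ij}^2/B_0^2)\le2$. If they are also identically distributed, we write $\xi$ for a generic entry and $\kappa_4:=\ee\xi^4-3$.
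\end{defn}

Let $G$ be a standard Gaussian matrix. The singular values $0\le x_1(t)\le\dots\le x_N(t)$ of $e^{-t/2}H+\sqrt{(1-e^{-t})/N}\,G$ have the law of the solution at time $t$ of
\begin{equation}\label{eq:dbm}
\mathrm dx_i=\frac{\mathrm dB_i}{\sqrt N}+\frac1{2N}\sum_{j\ne i}\Big(\frac1{x_i-x_j}+\frac1{x_i+x_j}\Big)\dd t-\frac{x_i}2\dd t+\1_{i=1}\dd\Lambda ,
\end{equation}
started from the singular values of $H$. The increasing process $\Lambda$ reflects $x_1$ at $0$.

Let $\rsc$ be the semicircle law on $[-2,2]$, define $\gamma_i$ by $2\rsc([0,\gamma_i])=i/N$, and write $\|x\|_N^2:=N^{-1}\sum_ix_i^2$. We normalize the Chebyshev polynomials by
\[
\sT_m(2\cos\theta)=\frac2m\cos m\theta,\qquad \sU_m(2\cos\theta)=\frac{\sin m\theta}{\sin\theta},\qquad m\ge1 .
\]
Then $\sT_m'=\sU_m$, and the $\sU_m$ form an orthonormal basis of $L^2(\rsc)$. For a small $\delta>0$ put $\varphi:=N^\delta$, $K:=\lfloor\varphi^2\rfloor$, and
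\begin{equation}\label{eq:Xi}
L_m(x):=\frac1N\sum_{i=1}^N\sT_m(x_i),\qquad \Xi(x):=\1_{\{x_N\le2+K^{-2}\}}\sum_{m\le K,\ m\text{ even}}\sU_m'(0)L_m(x).
\end{equation}
If every particle is moved by a small odd polynomial $g$ of low degree, then $\Xi$ changes by about $g'(0)$. So $\Xi$ measures the dilation at the origin.

\begin{thm}\label{thm:homog}
There is an absolute constant $C$ such that the following holds for all small $\delta>0$ and all large $N$. Let $T\in[\varphi^{-1},1]$, and let $x,y$ solve \eqref{eq:dbm} with deterministic initial data satisfying $\|x(0)-\gamma\|_N,\ \|y(0)-\gamma\|_N\le\varphi/N$. Put
\[
\lambda:=1+\ee\,\Xi(x(T))-\ee\,\Xi(y(T)).
\]
Then $|\lambda-1|\le\varphi^C/N$, and $x(T)$ and $y(T)$ can be coupled so that
\[
\ee\min\big\{1,\ |(Nx_1(T))^2-(\lambda Ny_1(T))^2|\big\}\le\varphi^CN^{-1-1/60}.
\]
\end{thm}

We have not tried to optimize the exponent $1/60$.

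\subsubsection{Discussion of methodology}

The usual coupling is not expected to give Theorem \ref{thm:homog}. Two configurations that differ by a dilation $1+O(1/N)$ run on clocks that differ by a similar factor, and driving them with the same noise produces a microscopic error of order $1/N$. We therefore dilate one flow first, using the exact scaling of the matrix model, and couple afterwards. The homogenized difference then vanishes to higher order at the origin at time $T$.

The rest has two steps and needs no induction on scales. The energy inequality shows that, at most times, the difference of the flows is close in $\ell^2$ to its homogenized version. At such a time we restart the flow from the coordinatewise maximum and minimum of the two configurations. The two new solutions trap the old ones. The difference of their Stieltjes transforms on the imaginary axis is positive, and along a characteristic it is a supermartingale up to a bounded factor. This carries the estimate down to the microscopic scale.

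\subsection{Quantitative universality at the hard edge}

\begin{thm}\label{thm:main}
Let $M$ be an admissible $N\times N$ matrix with i.i.d.\ entries. There are $C,c>0$, depending only on $B_0$, such that for all $s\ge0$,
\[
\Big|\pp[\fs(M)\le s]-F(s)-\frac{2\kappa_4-1}{4N}\,sF'(s)\Big|\le\frac{C\min\{s,1\}}{N^{1+1/100}}+Ce^{-cN}.
\]
\end{thm}

The Kolmogorov distance between $\fs(M)$ and its limit is thus $O(N^{-1})$, and it has exactly this order unless $\kappa_4=1/2$. For random signs $\kappa_4=-2$, so the probability is $s\,(1-\frac{5}{4N}+o(N^{-1}))$ whenever $e^{-cN/2}\le s\ll N^{-1/2}$.

\begin{cor}\label{cor:ST}
If $\ee\xi^4<7/2$, there is an $\alpha<1$ such that \eqref{eq:ST} holds for every $N\ge1$. In particular the Spielman--Teng conjecture is true. If $\ee\xi^4>7/2$, then for each $\alpha<1$ the inequality \eqref{eq:ST} fails for all large $N$.
\end{cor}

We do not decide the case $\ee\xi^4=7/2$, and we do not find the best $\alpha$.

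Theorem \ref{thm:homog} concerns smooth test functions and matrices with a Gaussian component. We pass to Theorem \ref{thm:main} in three steps.

First, a Schur complement reduces $\fs(M)$ to a $k\times k$ problem involving the last $k\approx\varphi$ rows. A Gaussian component in these rows makes the distribution function smooth, both in $s$ up to $s=0$ and in the matrix entries (Section \ref{sec:reg}). Smoothness in $s$ turns absolute errors into relative ones (Section \ref{sec:div}).

Second, we remove the Gaussian component (Section \ref{sec:remove}). No other law shares four moments with a random sign, so we do not match moments. We show instead that the distribution function depends smoothly on the size of the Gaussian component, and extrapolate to size zero. The small amount of smoothness needed to begin comes from arithmetic: the span of the bottom $N^{3/4}$ singular vectors of the first $N-k$ rows stays away from the integer lattice over a long range. This gives a local limit theorem with relative precision about $N^{-9/8}$.

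Third, the same local limit theorem for a single row shows that $\pp[\fs(M)\le s]$ is linear in $s$, to this precision, from $s=N^{-20}$ down to $s=e^{-cN}$ (Section \ref{sec:exp}).

\subsection{Related literature}

Edelman, Guionnet and P\'ech\'e \cite{EGP} discovered that the $1/N$ correction at the hard edge is governed by the kurtosis. They proved this for complex matrices with a Gaussian component of order one and for fixed $s$, using determinantal formulas. For Gaussian ensembles see also \cite{Bor,FT}. Che and Lopatto \cite{CheL} brought the DBM coupling to the least singular value. Wang \cite{W} obtained the first order relaxation estimate at the hard edge, and an explicit rate of convergence, by the method of \cite{Bou}. Quantitative universality without smoothness has also been studied by matching many moments, which requires entries with large support \cite{Zh}.

Several ingredients of our proof have earlier sources. The use of characteristics follows \cite{HL,Bou,LX}. Our homogenized function is a Chebyshev expansion of the one in \cite{Bou,LX}; such an expansion is also used in \cite{ChenLi}. The extrapolation is Richardson's, and plays the role of the reverse heat flow of \cite{EPRSY}. A reduction to a small matrix is central in \cite{TV}. The arithmetic input is from \cite{RV09}. The plan of Section \ref{sec:exp}, which is to expose one row, use the secular equation, and rescale $s$ by Fourier analysis, is due to \cite{SSS}. It needs an approximate negative correlation inequality of the kind developed in \cite{CJMS,SSS}. Lemma \ref{lem:neg} is a simple version that suffices here.

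\section{Preliminaries}

\subsection{Notation}

An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. The exponent $C$ in a factor $\varphi^C$ may change from line to line, but it is always an absolute constant. It does not depend on $\delta$ or on the order of any derivative. We fix $\delta$ so small that every such factor is at most $N^{1/1000}$. Multiplicative constants, including those in $\lesssim$, $\asymp$ and $O(\cdot)$, may depend on $\delta$, on $B_0$, and on orders of derivatives.

We use the Hanson--Wright inequality \cite{RV13} in the following form. If $X$ has independent centered subgaussian coordinates, then $\|X^TQX-\ee X^TQX\|_{L^p}\le C_p\|Q\|_{\rm HS}$.

\subsection{Rigidity and local laws}

\begin{thm}[\cite{AEK}, and \cite{BEKYY} at the soft edge]\label{thm:ll}
Let $M$ be an admissible $N\times N$ matrix, and let $x$ be the singular values of $H=M/\sqrt N$. Put $\mathcal H=\left(\begin{smallmatrix}0&H\\H^T&0\end{smallmatrix}\right)$ and $\cG(z)=(\mathcal H-z)^{-1}$, and let $m_{\rm sc}$ be the Stieltjes transform of $\rsc$. For each $\eps>0$, w.o.p.,
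\[
|x_i-\gamma_i|\le \frac{N^{\eps-2/3}}{(N+1-i)^{1/3}},\qquad
|\cG_{ab}(z)-\delta_{ab}m_{\rm sc}(z)|\le N^\eps\Big(\sqrt{\frac{\operatorname{Im}m_{\rm sc}(z)}{N\eta}}+\frac1{N\eta}\Big)
\]
for all $i,a,b$ and all $|z|\le10$ with $\eta=\operatorname{Im}z\ge N^{\eps-1}$.
\end{thm}

In particular, for each $\eps>0$, w.o.p.\ $\|x-\gamma\|_N\le N^{\eps-1}$, $\fs(M)\le N^\eps$, and the counting functions of $x$ and $\gamma$ differ by at most $N^\eps$.

\subsection{Invertibility and arithmetic structure}

Let $1\le k\le\sqrt N$ and let $A$ be an admissible $(N-k)\times N$ matrix with i.i.d.\ entries. We write $s_1\le\dots\le s_{N-k}$ for the singular values of $\sqrt NA$. For a unit vector $e$ and suitable small constants $c',c''>0$, let
\[
\mathrm{LCD}(e):=\inf\big\{\theta>0:\operatorname{dist}(\theta e,\mathbb Z^N)<\min\{c'\theta,c''\sqrt N\}\big\}.
\]

\begin{thm}[\cite{RV09}]\label{thm:RV}
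The following hold with constants depending only on $B_0$.
\begin{enumerate}
\item[(i)] $\pp[s_1\le a(k+1)]\le(Ca)^{k+1}+e^{-cN}$ for all $a>0$.
\item[(ii)] With probability at least $1-Ce^{-cN}$ we have $\|A\|\le C\sqrt N$, and every unit vector $e$ with $\mathrm{LCD}(e)\le \exp(cN/k)$ satisfies $\|Ae\|\ge c\min\{\sqrt N,N/\mathrm{LCD}(e)\}$.
\end{enumerate}
\end{thm}

Part (i) is Theorem 1.1 of \cite{RV09}. Part (ii) combines the bound for compressible vectors with the bound for level sets of the LCD, summed over dyadic levels; see Lemmas 2.6, 3.6 and 4.8 there. Write $\hat\xi(a):=\ee e^{ia\xi}$.

\begin{cor}\label{cor:arith}
On the event in (ii) the following holds, after decreasing $c$. If $w\in\rr^N$ satisfies $\|w\|\le e^{cN/k}$ and $\|Aw\|\le c\sqrt N\min\{\|w\|,\sqrt N\}$, then
\[
\sum_j\big(1-|\hat\xi(w_j)|^2\big)\ge c\min\{\|w\|^2,N\}.
\]
\end{cor}

\begin{proof}
Let $\xi'$ be an independent copy of $\xi$. We have $1-|\hat\xi(a)|^2=\ee[1-\cos a(\xi-\xi')]$ and $\pp[\frac12\le|\xi-\xi'|\le C]\ge c$. So the sum is at least $c\min_b\operatorname{dist}(bw,\mathbb Z^N)^2$, where $b$ ranges over $[1/(4\pi),C]$. Suppose that this distance is less than $\min\{c'b\|w\|,c''\sqrt N\}$ for some such $b$. Then $\mathrm{LCD}(w/\|w\|)\le b\|w\|$, and (ii) gives $\|Aw\|\gtrsim\min\{\sqrt N\|w\|,N\}$. This contradicts the hypothesis if $c$ is small.
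\end{proof}

\subsection{Properties of the flow}

Equation \eqref{eq:dbm} has a unique strong solution from any ordered initial data, and the particles do not collide at positive times \cite{CeL,GM}. The link with the matrix model is due to Bru \cite{Bru}. For two solutions $x,y$ with the same noise, put $w=x-y$ and
\[
b^\pm_{ij}:=\frac1{2N(x_i\pm x_j)(y_i\pm y_j)},\qquad
\mathcal D:=\frac1N\sum_{i<j}\Big(b^-_{ij}(w_i-w_j)^2+b^+_{ij}(w_i+w_j)^2\Big).
\]

\begin{lem}\label{lem:flow}
We have $\|w(t)\|_N^2+2\int_0^t\mathcal D\le\|w(0)\|_N^2$. If $x(0)\le y(0)$ coordinatewise, then $x(t)\le y(t)$ for all $t$.
\end{lem}

\begin{proof}
We have $b^-_{ij}\ge b^+_{ij}\ge0$, and apart from the reflection terms,
\[
\dot w_i=-\sum_{j\ne i}\Big((b^-_{ij}-b^+_{ij})(w_i-w_j)+2b^+_{ij}w_i\Big)-\frac{w_i}2 .
\]
Multiply by $w_i$ for the first claim and by $\max\{w_i,0\}$ for the second, and sum over $i$. In both cases the reflection terms are nonpositive, since $w_1\le0$ when $x_1=0$ and $w_1\ge0$ when $y_1=0$.
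\end{proof}

Let $\mu=\frac1{2N}\sum_i(\delta_{x_i}+\delta_{-x_i})$. For a smooth even $f$, It\^o's formula reads
\begin{equation}\label{eq:ito}
\begin{split}
\mathrm d\mu(f)={}&\Big(\frac12\iint\frac{f'(a)-f'(b)}{a-b}\mu(\mathrm da)\mu(\mathrm db)-\frac12\mu(af')+\frac1{4N}\mu\big(f''-f'/a\big)\Big)\dd t\\
&+N^{-3/2}\sum_if'(x_i)\dd B_i .
\end{split}
\end{equation}

\section{Homogenization by monotone coupling}

In this section we prove Theorem \ref{thm:homog}. The index $m$ is always even, and $J:=\lfloor N^{1/8}\rfloor$.

\subsection{The coupling}

Let $x^G$ be the stationary solution of \eqref{eq:dbm}. By a union bound over a fine grid of times and the continuity of the matrix process, it satisfies the rigidity in Theorem \ref{thm:ll} on any bounded time interval, w.o.p. Comparing with $x^G$ by Lemma \ref{lem:flow}, we see that any solution started within $\varphi^C/N$ of $\gamma$ satisfies, w.o.p.\ at all such times,
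\begin{equation}\label{eq:apriori}
\|x(t)-\gamma\|_N\le\varphi^C/N,\qquad\text{and hence}\qquad \max_i|x_i(t)-\gamma_i|\le\varphi^CN^{-1/2}.
\end{equation}
When we bound a martingale using \eqref{eq:apriori}, it is understood to be stopped at the first violation. We also record that $N^{-1}\sum_i(\gamma_i-\gamma_{i-1})^2\lesssim N^{-2}$, and that
\begin{equation}\label{eq:cheb}
|\sT_m^{(j)}(a)|\lesssim m^{2j-1}\qquad\text{for }|a|\le2+m^{-2}.
\end{equation}

It follows that $|\lambda-1|\le\varphi^C/N$. Since $\int a\,\sU_m(a)\dd\rsc=\delta_{m2}$ and $\sU_2'(0)=1$, Taylor expansion gives, w.o.p.,
\[
\Xi(\lambda y(T))=\Xi(y(T))+\lambda-1+O(\varphi^CN^{-2}).
\]
Define $T'$ by $1-e^{-T'}=\lambda^2(1-e^{-T})$, so that $|T'-T|\le\varphi^C/N$. By the matrix model, $\lambda y(T)$ has the law at time $T'$ of the solution started from $\lambda e^{(T'-T)/2}y(0)$.

We couple this solution with $x$ as follows. The one that has to run longer runs alone for a time $|T-T'|$. After that both use the same noise, so that they finish together. From now on $y$ denotes the dilated solution, the common time interval starts at $0$, and its length is again called $T$. Thus $T\ge1/(2\varphi)$, both solutions satisfy \eqref{eq:apriori}, and
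\begin{equation}\label{eq:match}
\ee\,\Xi(x(T))-\ee\,\Xi(y(T))=O(\varphi^CN^{-2}).
\end{equation}
We have to bound $N^2|x_1(T)^2-y_1(T)^2|$.

\subsection{The homogenized function}

Let $W_t$ be the odd step function equal to $w_i(t)=x_i(t)-y_i(t)$ on $(\gamma_{i-1},\gamma_i]$. Put
\[
d_m(t):=L_m(x(t))-L_m(y(t)),\qquad \bar w_t:=\sum_{m\le K}e^{-mt/2}d_m(0)\,\sU_m .
\]

\begin{lem}\label{lem:modes}
W.o.p., for all $m\le J$, $t\in[0,T]$ and $|a|\le2$,
\begin{align}
|d_m(t)-e^{-mt/2}d_m(0)|&\le\varphi^Cm^7N^{-2},\label{eq:modes}\\
|\bar w_t(a)|&\le\varphi^CN^{-1}|a|\,\big(N^{-1/2}+T-t+a^2\big).\label{eq:flat}
\end{align}
\end{lem}

\begin{proof}
Use \eqref{eq:ito} with $f=\sT_m$ and write $\mu=\rsc+\nu$. The term of order zero in the first two terms of the drift vanishes. The linear term is given by the identity
\[
\int\frac{\sU_m(a)-\sU_m(b)}{a-b}\rsc(\mathrm db)-\frac a2\sU_m(a)=\sU_{m-1}(a)-\frac a2\sU_m(a)=-\frac m2\sT_m(a).
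\]
By \eqref{eq:apriori}, the Wasserstein distance from $\mu$ to $\rsc$ is at most $\varphi^C/N$. So the quadratic term is at most $\varphi^CN^{-2}\sup|\sT_m^{(4)}|$. With deterministic constants $c_m=O(m^3)$ we obtain
\begin{equation}\label{eq:modeSDE}
\mathrm d\nu(\sT_m)=\Big(-\frac m2\nu(\sT_m)+\frac{c_m}N+O(\varphi^Cm^7N^{-2})\Big)\dd t+N^{-3/2}\sum_i\sU_m(x_i)\dd B_i .
\end{equation}
Subtract the equations for $x$ and $y$. The resulting martingale has quadratic variation at most $\varphi^Cm^6N^{-4}$ by \eqref{eq:apriori} and \eqref{eq:cheb}, so \eqref{eq:modes} follows from the exponential martingale inequality.

By \eqref{eq:modeSDE}, during the initial period of length at most $\varphi^C/N$, each $L_m$ with $m\le K$ moves by at most $\varphi^CN^{-3/2}$. Hence $\bar w_T'(0)$ is w.o.p.\ within $\varphi^CN^{-3/2}$ of a deterministic number. By \eqref{eq:modes} it also equals $\Xi(x(T))-\Xi(y(T))+O(\varphi^CN^{-2})$. Since $|\Xi|\le\varphi^C$, we conclude from \eqref{eq:match} that $|\bar w_T'(0)|\le\varphi^CN^{-3/2}$. Finally $\bar w_t$ is odd, and its derivatives in $(t,a)$ of order at most three are bounded by $\varphi^C/N$. This gives \eqref{eq:flat}.
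\end{proof}

\begin{lem}\label{lem:strong}
W.o.p., $\int_{T/2}^T\|W_t-\bar w_t\|^2_{L^2(\rsc)}\dd t\le\varphi^CN^{-2-1/8}$.
\end{lem}

\begin{proof}
Let $\hat W_m=\int W_t\,\sU_m\dd\rsc$. By Taylor expansion, \eqref{eq:apriori} and Cauchy--Schwarz, $|\hat W_m-d_m(t)|\le\varphi^Cm^3N^{-2}$ for $m\le J$. For $m>K$ and $t\ge T/2$, the factor $e^{-mt/2}$ is smaller than any power of $N$. So by \eqref{eq:modes} the modes $m\le J$ contribute at most $\varphi^CJ^{15}N^{-4}\le\varphi^CN^{-2-1/8}$.

For the other modes let $r=1-1/J$. At $a=2\cos\theta$ and $b=2\cos\theta'$, the Poisson kernel is
\[
p(a,b):=\sum_{l\ge1}r^{l-1}\sU_l(a)\sU_l(b)=\frac{1-r^2}{|1-re^{i(\theta+\theta')}|^2\,|1-re^{i(\theta-\theta')}|^2}\lesssim\frac{J^{-1}}{J^{-4}+(a-b)^2}.
\]
The lengths of the quantile cells and the displacements in \eqref{eq:apriori} are at most $J^{-2}$. So if $a$ is in the $i$th cell and $\pm b$ is in the $j$th, with $i\ne j$, then $p(a,b)\lesssim J^{-1}Nb_{ij}^{\mp}$. For $i=j$ we use $p\lesssim J^3$. Therefore
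\[
\sum_{m>J}\hat W_m^2\lesssim\sum_m(1-r^{m-1})\hat W_m^2=\frac12\iint p\,(W_t(a)-W_t(b))^2\dd\rsc\dd\rsc\lesssim\frac{\mathcal D}J+\frac{J^3}N\|w\|_N^2 .
\]
Integrate in time and use Lemma \ref{lem:flow}.
\end{proof}

\subsection{Ordered solutions along a characteristic}

Put
\[
\psi_\eta(a):=\frac\eta{a^2+\eta^2},\qquad \fm(x,\eta):=\frac1N\sum_i\psi_\eta(x_i),\qquad \fm_{\rm sc}(\eta):=\frac{\sqrt{\eta^2+4}-\eta}2 .
\]
Let $\eta_t$ solve $\dot\eta_t=-\fm_{\rm sc}(\eta_t)-\eta_t/2$ with $\eta_T=\varphi^2/N$. Then $\eta_t\asymp\eta_T+T-t$. For a configuration $x$, define
\[
e_t(x):=|\fm(x,\eta)-\fm_{\rm sc}(\eta)|+\eta\,|\partial_\eta\fm(x,\eta)-\fm_{\rm sc}'(\eta)|\qquad\text{at }\eta=\eta_t .
\]

\begin{lem}\label{lem:D}
Let $x^-\le x^+$ be solutions with the same noise, and let $D_t:=\fm(x^-(t),\eta_t)-\fm(x^+(t),\eta_t)$. Then $D_t\ge0$ and
\[
\mathrm dD_t=D_t\,O\Big(1+\frac{e_t(x^-)+e_t(x^+)}{\eta_t}+\frac1{N\eta_t^2}\Big)\dd t+\mathrm d\mathcal M_t ,
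\]
where $\mathcal M$ is a martingale with $\mathrm d\langle\mathcal M\rangle_t\lesssim N^{-2}\eta_t^{-3}\,\fm(x^-(t),\eta_t)\dd t$.
\end{lem}

\begin{proof}
For fixed $\eta$, the drift of $\fm$ in \eqref{eq:ito} is
\[
\Big(\fm+\frac\eta2\Big)\partial_\eta\fm+\frac\fm2+\frac1{4N}\mu(\chi_\eta),\qquad \chi_\eta(a):=\frac{8\eta a^2}{(a^2+\eta^2)^3}.
\]
Write $\fm^\pm$ and $\mu^\pm$ for the quantities attached to $x^\pm$. Along the characteristic, the drift of $D$ is
\[
(\fm^--\fm_{\rm sc})\,\partial_\eta D+\big(\partial_\eta\fm^++\tfrac12\big)D+\tfrac1{4N}(\mu^--\mu^+)(\chi_\eta).
\]
Since $\psi_\eta$ decreases on $[0,\infty)$, we have $D=N^{-1}\sum_i\int_{x_i^-}^{x_i^+}|\psi_\eta'|$. The pointwise bounds
\begin{equation}\label{eq:pointwise}
|\partial_\eta\psi_\eta'|\lesssim|\psi_\eta'|/\eta,\qquad|\chi_\eta'|\lesssim|\psi_\eta'|/\eta^2
\end{equation}
show that $|\partial_\eta D|\lesssim D/\eta$ and that the last term is $O(D/(N\eta^2))$. The bound on $\langle\mathcal M\rangle$ follows from $(\psi_\eta')^2\le4\eta^{-3}\psi_\eta$.
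\end{proof}

\subsubsection{Proof of Theorem \ref{thm:homog}}

\emph{Step 1: control of $e_t$.} Let $\underline x$ and $\overline x$ be the solutions started at time $0$ from the coordinatewise minimum and maximum of $x(0)$, $y(0)$ and $x^G(0)$. Let $\overline D$ be the quantity of Lemma \ref{lem:D} for this pair. Then $\overline D_0\le\varphi^C/N$ w.o.p. By \eqref{eq:pointwise}, any configuration $x'$ between $\underline x(t)$ and $\overline x(t)$ has $e_t(x')\le e_t(x^G(t))+C\overline D_t$. Let $\tau_1$ be the first time at which
\[
e_t(x^G(t))\ge\frac{\varphi}{N\eta_t}\qquad\text{or}\qquad\overline D_t\ge\frac\varphi{N\eta_t}+N^{-1/2}.
\]
Up to $\tau_1$, the growth rate in Lemma \ref{lem:D} for any pair trapped between $\underline x$ and $\overline x$ is at most $C(1+N^{-1/2}\eta_t^{-1}+\varphi N^{-1}\eta_t^{-2})$. The integral of this over $[0,T]$ is bounded. The stopped martingale satisfies $|\mathcal M_t|\le\varphi^{1/2}/(N\eta_t)$ for all $t$, w.o.p., by the exponential inequality on dyadic ranges of $\eta_t$. Gronwall's inequality gives $\overline D_t\lesssim\varphi^C/N+\varphi^{1/2}/(N\eta_t)$ up to $\tau_1$. Together with the rigidity of $x^G$, this shows that $\tau_1>T$ w.o.p.

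\emph{Step 2: a good time.} Let $\ell:=N^{-1/60}$. By Lemma \ref{lem:strong}, w.o.p.\ some $t\in[T-2\ell,T-\ell]$ satisfies $\|W_t-\bar w_t\|_{L^2(\rsc)}\le\varphi^CN^{-17/16}\ell^{-1/2}$. At this time $\eta=\eta_t\asymp\ell$. We use \eqref{eq:apriori} and \eqref{eq:flat}, together with $|\psi_\eta'|\lesssim\eta^{-2}$, $|\psi_\eta''|\lesssim\eta^{-3}$, $\int_{-2}^2|a\psi_\eta'|\lesssim1$ and $\int_{-2}^2|a^3\psi_\eta'|\lesssim\eta$. They give
\begin{equation}\label{eq:goodtime}
\begin{split}
\frac1N\sum_i|\psi_\eta(x_i)-\psi_\eta(y_i)|&\le\int|\psi_\eta'W_t|\dd\rsc+\frac{\varphi^C}{N^2\ell^3}\\
&\le\frac{\varphi^C}N\big(\ell+N^{-1/16}\ell^{-5/2}\big)\le\varphi^CN^{-61/60}.
\end{split}
\end{equation}
Let $\tau_0$ be the first time after $T-2\ell$ at which the left side of \eqref{eq:goodtime}, with $\eta=\eta_t$, obeys the final bound. This is a stopping time, and $\tau_0\le T$ w.o.p.

\emph{Step 3: restarting.} At time $\tau_0$ start solutions $x^\pm$ from the coordinatewise maximum and minimum of $x(\tau_0)$ and $y(\tau_0)$. By Lemma \ref{lem:flow}, from then on $\underline x\le x^-\le x,y\le x^+\le\overline x$. For this pair, $D_{\tau_0}$ is the left side of \eqref{eq:goodtime}. By Lemma \ref{lem:D} and Step 1,
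\[
\ee\big[D_T\,\1_{\{\tau_0\le T<\tau_1\}}\big]\le\varphi^CN^{-61/60}.
\]
On this event, at $\eta=\eta_T$, both $x(T)$ and $y(T)$ have $\fm=1+o(1)$ and $\eta\,\partial_\eta\fm=o(1)$. Since
\[
\fm-\eta\,\partial_\eta\fm=\frac1N\sum_i\frac{2\eta^3}{(x_i^2+\eta^2)^2}\le\frac{2\eta^2}{x_1^2+\eta^2}\,\fm ,
\]
we get $x_1(T),y_1(T)\le2\eta_T$. Therefore
\[
N^2|x_1(T)^2-y_1(T)^2|\le25N^2\eta_T^3\,|\psi_{\eta_T}(x_1(T))-\psi_{\eta_T}(y_1(T))|\le25\varphi^6D_T .
\]
This proves the theorem.\qed

\section{Regularized distribution functions}\label{sec:reg}

\subsection{Reduction to a small matrix}

Write $M=\binom AY$, where $Y$ consists of the last $k$ rows. Let $v_i$ be the right singular vector of $A$ belonging to $s_i$, and let $P$ be the projection onto $\ker A$. When $s_1>0$, let $V$ be an $N\times k$ matrix whose columns are an orthonormal basis of $\ker A$. For $0\le s<s_1$ put
\[
Z:=YV,\qquad g_i:=Yv_i,\qquad Q(s):=\sum_i\frac{v_iv_i^T}{s_i^2-s^2},\qquad S(s):=\frac IN+YQ(s)Y^T .
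\]
The Schur complement of the upper block in $MM^T-s^2/N$ is $ZZ^T-s^2S(s)$. Hence
\begin{equation}\label{eq:schur}
\fs(M)\le s\quad\Longleftrightarrow\quad\smin\big(S(s)^{-1/2}Z\big)\le s\qquad(0\le s<s_1).
\end{equation}
Note that $S(s)$ increases with $s$, and that $\smin(S^{-1/2}Z)$ decreases as $S$ increases.

Until the end of Section \ref{sec:remove} we take $k=\lceil\varphi\rceil$, unless we say otherwise. With $W$ a standard Gaussian $k\times k$ matrix, define
\[
\Gamma_\tau(Z,S,s):=\pp\big[\smin\big(S^{-1/2}(Z+\sqrt\tau W)\big)\le s\big].
\]
It satisfies the heat equation $\partial_\tau\Gamma_\tau=\frac12\Delta_Z\Gamma_\tau$.

\begin{lem}\label{lem:Gamma}
Let $\|Z\|,\|S\|,\|S^{-1}\|\le\varphi^C$, $0<\tau\le2$ and $s\ge0$. Every partial derivative of $\Gamma_\tau$ of order $j$ in $(Z,S,s)$ is $O\big((\varphi^C\tau^{-1/2})^j\big)$. At $s=0$ the derivatives are one-sided.
\end{lem}

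\begin{proof}
We may use $B=S^{1/2}$ as a variable in place of $S$. The density of $X=B^{-1}(Z+\sqrt\tau W)$ is
\[
p(X)=(2\pi\tau)^{-k^2/2}(\det B)^k\,e^{-\|W(X)\|_{\rm HS}^2/2},\qquad W(X)=\tau^{-1/2}(BX-Z).
\]
Use singular value coordinates and shift each singular value by $s$. With $X_s=O_1(\operatorname{diag}\sigma+s)O_2$ and $\Pi(s)=\prod_{i<l}(\sigma_i+\sigma_l+2s)$, this gives
\begin{equation}\label{eq:svd}
1-\Gamma_\tau(Z,S,s)=c_k\iint\mathrm dO_1\dd O_2\int_{\rr_+^k}\prod_{i<l}|\sigma_i-\sigma_l|\;\Pi(s)\,p(X_s)\dd\sigma .
\end{equation}
Since $\|X\|\le\varphi^C(1+\|W(X)\|)$, a derivative of $p(X_s)$ of order $j$ in $(Z,B,s)$ is bounded by $C_j(\varphi^C\tau^{-1/2})^j(1+\|W(X_s)\|_{\rm HS})^{2j}p(X_s)$. The polynomial $\Pi$ has nonnegative coefficients, so $0\le\Pi^{(j)}(s)\le j!\,h^{-j}\Pi(s+h)$ for every $h>0$.

Choose $h=\sqrt\tau\varphi^{-C}$ so that $\|W(X_{s+h})-W(X_s)\|_{\rm HS}\le1/k$. Then
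\[
p(X_s)\le\exp\big(\|W(X_{s+h})\|_{\rm HS}/k\big)\,p(X_{s+h}).
\]
Differentiate \eqref{eq:svd}, insert these bounds, and undo the change of variables at $s+h$. A derivative of order $j$ is then at most $C_j(\varphi^C\tau^{-1/2})^j\,\ee[(2+\|W\|_{\rm HS})^{2j}e^{\|W\|_{\rm HS}/k}]$. The expectation is $O(k^{2j})$.
\end{proof}

\subsection{Regularity}

Let $M=\binom AY$ be admissible, and suppose that $A$ has i.i.d.\ entries. Let $G,G'$ be independent standard Gaussian $k\times N$ matrices. For $\tau\in[0,1]$ define
\[
\cP_\tau(s):=\pp\Big[\fs\binom A{Y+\sqrt\tau\,G'P}\le s\Big].
\]
Thus $\cP_0$ is the distribution function of $\fs(M)$. Suppose that $Y=Y'+\sqrt b\,G$, where $b\in[0,1)$, the entries of $Y'$ are independent, centered and subgaussian, and $A,Y',G$ are independent. Moving the part of $G$ that lies in $\ker A$ into $G'$, we get $\cP_\tau(s)=\ee\,\Phi_{\tau,s}(A,Y',G)$, where
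\[
\Phi_{\tau,s}(A,Y',G):=\pp_{G'}\Big[\fs\binom A{Y'+\sqrt b\,G(I-P)+\sqrt{\tau+b}\,G'P}\le s\Big]\in[0,1].
\]
For $s<s_1$, \eqref{eq:schur} gives
\begin{equation}\label{eq:Phi}
\Phi_{\tau,s}=\Gamma_{\tau+b}\big(Y'V,S(s),s\big).
\end{equation}

\begin{lem}\label{lem:Phi}
Let $s_*:=ck$ for a small constant $c$. W.o.p.\ the following hold for all $s\in[0,s_*]$ and $\tau\in[0,1]$.
\begin{enumerate}
\item[(i)] $s_1\ge4s_*$, $s_i\asymp k+i$, and $\|Y'V\|,\|S(s)\|,\|S(s)^{-1}\|\le\varphi^C$.
\item[(ii)] If $b\ge\varphi^{-1}$, then $|\partial_s^j\partial_\tau^l\Phi_{\tau,s}|\lesssim\varphi^{C(j+l)}$.
\item[(iii)] If $\tau+b>0$, every partial derivative of $\Phi_{\tau,s}$ of order $j$ in the entries of $(A,Y')$ is $O(\beta^j)$, where $\beta:=\varphi^C(N(\tau+b))^{-1/2}$. This holds at every point whose entrywise $\ell^1$ distance from $(A,Y')$ is at most $N^{1/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
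The bounds on $s_i$ follow from Theorem \ref{thm:RV}(i), from rigidity, and from the interlacing $\sigma_i(M)\le\sigma_i(A)\le\sigma_{i+k}(M)$. For the lower bound on $S$, keep only the terms $i>k^4$ of $Q(0)$. Their sum has trace of order $k^{-4}$ and Hilbert--Schmidt norm of order $k^{-6}$. The Hanson--Wright inequality, applied to each entry, gives $S(s)\ge ck^{-4}I$.

Let $\mathcal A=\sqrt N\left(\begin{smallmatrix}0&A\\A^T&0\end{smallmatrix}\right)$. Its eigenvalues are the $\pm s_i$ and $k$ zeros, and $\mathcal A/N$ is obtained from $\mathcal H$ by deleting a set $\mathcal I$ of $k$ indices. The resolvent of $\mathcal A/N$ has diagonal entries $\cG_{aa}-\cG_{a\mathcal I}(\cG_{\mathcal I\mathcal I})^{-1}\cG_{\mathcal Ia}$. At $\operatorname{Im}z=k^4/N$ the error in the local law is at most $k^{-3/2}$, so these entries are bounded. Hence every unit eigenvector of $\mathcal A$ has coordinates $O(k^2N^{-1/2})$.

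Let $\mathcal V$ consist of the coordinate vectors multiplied by $\sqrt N$, the rows of $Y'$ and $G$, and the columns of $V$. The last three families are placed in the second block. Since $Y'$ and $G$ are independent of $A$, w.o.p.\ all inner products between $\mathcal V$ and an orthonormal eigenbasis of $\mathcal A$ are at most $\varphi^C$. With $R(z)=(\mathcal A-z)^{-1}$ and $s_i\asymp k+i$, we get
\begin{equation}\label{eq:R}
|\langle a,R(z)a'\rangle|\le\varphi^C\qquad(a,a'\in\mathcal V,\ |z|=2s_*).
\end{equation}
The lower right block of $R$ is $R_{22}(z)=-P/z+zQ(z)$. Integrating over $|z|=2s_*$,
\begin{equation}\label{eq:contour}
P=-\oint R_{22}(z)\frac{\mathrm dz}{2\pi i},\qquad Q(s)=\oint\frac{R_{22}(z)}{z(z-s)}\frac{\mathrm dz}{2\pi i}.
\end{equation}
This gives the upper bounds in (i), and bounds the derivatives of $S$ in $s$ by $O(\varphi^C)$. Part (ii) now follows from \eqref{eq:Phi}, Lemma \ref{lem:Gamma} and the heat equation.

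Changing an entry of $A$ by $\epsilon$ adds $\epsilon N^{-1/2}(aa'^T+a'a^T)$ to $\mathcal A$, with $a,a'\in\mathcal V$. Changing an entry of $Y'$ adds $\epsilon N^{-1/2}a$ to one of its rows. So in the $\ell^1$ neighborhood in (iii), the resolvent expansion converges, and the quantities in \eqref{eq:R} change by at most $\varphi^CN^{-1/4}$. Their derivatives of order $j\ge1$ in the entries are $O((\varphi^CN^{-1/2})^j)$. No eigenvalue crosses the contour, and the kernel of the perturbed $A$ has dimension at least $k$. So the $k$ eigenvalues inside the contour remain zero, and \eqref{eq:Phi} and \eqref{eq:contour} remain valid.

If $\tilde P$ is the perturbed projection, use $\tilde PV(V^T\tilde PV)^{-1/2}$ as the basis of the perturbed kernel. By \eqref{eq:contour}, the two matrix arguments of $\Gamma$ in \eqref{eq:Phi} still satisfy the bounds in (i), and their derivatives of order $j\ge1$ are $O((\varphi^CN^{-1/2})^j)$. Lemma \ref{lem:Gamma} and the chain rule give (iii).
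\end{proof}

Restricting the expectation of $\Phi_{\tau,s}$ to the event of the lemma, we obtain the following.

\begin{cor}\label{cor:smooth}
If $b\ge\varphi^{-1}$, then on $[0,1]\times[0,s_*]$ we have $\cP_\tau(s)=\hat\cP(\tau,s)+O(N^{-100})$ for a function $\hat\cP$ with $|\partial_s^j\partial_\tau^l\hat\cP|\lesssim\varphi^{C(j+l)}$.
\end{cor}

\section{Gaussian divisible matrices}\label{sec:div}

Fix the entry $\xi$ of Theorem \ref{thm:main}. We deform it while keeping three moments fixed. Let $\xi^*$ be the two-point variable with mean $0$, variance $1$ and third moment $2\ee\xi^3$. For $t\in[0,1/4]$, let $\zeta_t$ equal $\xi^*$ with probability $(1-t)^{-3/2}-1$ and $\xi$ otherwise. With $g$ an independent standard Gaussian, put
\[
\xi_t:=\sqrt{1-t}\,\zeta_t+\sqrt t\,g,\qquad\kappa(t):=\ee\xi_t^4-3 .
\]
The $\xi_t$ are uniformly subgaussian, and their moments are smooth in $t$. The first three moments do not depend on $t$.

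Let $M^{t,u}=\binom AY$ have entries distributed as $\xi_t$ in $Y$ and as $\xi_u$ in $A$. Write $\cP^{t,u}_\tau$ for the corresponding functions. Let $C_1\ge1$ be an absolute constant, which is fixed in Lemma \ref{lem:extra}.

\begin{prop}\label{prop:div}
For $t\in[\varphi^{-1},1/4]$, $u\in[\varphi^{-C_1},1/4]$ and $s\in[0,s_*/2]$,
\[
\cP_0^{t,u}(s)=F(s)+\frac{2\kappa(u)-1}{4N}sF'(s)+O\big(\varphi^CN^{-61/60}s+N^{-100}\big).
\]
\end{prop}

We need two computations, whose proofs are in the appendix. We write $\Xi(M)$ for $\Xi$ evaluated at the singular values of $M/\sqrt N$, and $M^G$ for a standard Gaussian matrix.

\begin{lem}\label{lem:gauss}
We have $\pp[\fs(M^G)\le s]=F(s)-\frac1{4N}sF'(s)+O(N^{-2})$ uniformly in $s\ge0$.
\end{lem}

\begin{lem}\label{lem:shift}
Let $M$ be admissible, and let $\bar\kappa$ be the average of the fourth cumulants of its entries. Then $\ee\,\Xi(M)-\ee\,\Xi(M^G)=-\bar\kappa/(2N)+O(\varphi^CN^{-3/2})$.
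\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:div}]
Let $T=\varphi^{-C_1}$. Both $M^{t,u}$ and $M^G$ have the form $e^{-T/2}M'+\sqrt{1-e^{-T}}\,G$ with $M'$ admissible. Condition on $M'$ and apply Theorem \ref{thm:homog}, with $\varphi^{C_1}$ in place of $\varphi$ and with $y(0)=\gamma$. Its hypothesis holds w.o.p. Put $q=(Ny_1(T))^2$. Let $f$ be supported in $[0,s_*^2]$, with $\|f\|_{C^2}\le\varphi^C$. Expand $f(\lambda^2q)$ to first order in $\lambda-1$ and average over $M'$. For $M\in\{M^{t,u},M^G\}$ we get
\[
\ee f(\fs(M)^2)=\ee f(q)+2\big(\ee\,\Xi(M)-\ee\,\Xi(y(T))\big)\,\ee[qf'(q)]+O(\varphi^CN^{-61/60}).
\]
Subtract the two identities and use Lemma \ref{lem:shift}, where $\bar\kappa=\kappa(u)+O(k/N)$. By Theorem \ref{thm:homog} for $M^G$ and Lemma \ref{lem:gauss},
\[
\ee[qf'(q)]=\int s^2f'(s^2)F'(s)\dd s+O(\varphi^C/N).
\]
Let $E(s):=\hat\cP^{t,u}(0,s)-F(s)-\frac{2\kappa(u)-1}{4N}sF'(s)$, with $\hat\cP^{t,u}$ from Corollary \ref{cor:smooth}. Integration by parts and Lemma \ref{lem:gauss} now give
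\begin{equation}\label{eq:weak}
\int E(s)\,\frac{\mathrm d}{\mathrm ds}f(s^2)\dd s=O(\varphi^CN^{-61/60}).
\end{equation}

We have $|E^{(j)}|\lesssim\varphi^{C_2j}$ for an absolute constant $C_2$. Put $h=\varphi^{-C_2-1}$. Choose $\chi\in C_c^\infty(1,2)$ with $\int\chi(a)a^j\dd a=\delta_{j1}$ for $0\le j\le\lceil3/\delta\rceil$. Taylor expansion gives, for $0\le s\le s_*/2$,
\[
E'(s)=h^{-2}\int\chi\Big(\frac{s'-s}h\Big)E(s')\dd s'+O(N^{-2}).
\]
The integral has the form \eqref{eq:weak}. Indeed the kernel has integral zero and is supported in $s'\ge h$, so the corresponding $f$ has the required support and $\|f\|_{C^2}\le\varphi^C$. Therefore $|E'(s)|\le\varphi^CN^{-61/60}$. Since $M^{t,u}$ has a density, $E(0)=O(N^{-100})$. Integrating from $0$ to $s$ finishes the proof.
\end{proof}

\section{Removing the Gaussian component}\label{sec:remove}

From now on $M=M^{0,0}$ is the matrix of Theorem \ref{thm:main}, and $\cP_\tau=\cP_\tau^{0,0}$. Fix $n:=\lceil200/\delta\rceil$ and put $c_j:=(-1)^{j+1}\binom nj$, so that $\sum_{j=1}^nc_j=1$. For a smooth function $f$,
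\begin{equation}\label{eq:rich}
f(t)-\sum_{j=1}^nc_jf(t+jh)=(-1)^n\int_{[0,h]^n}f^{(n)}(t+a_1+\dots+a_n)\dd a .
\end{equation}

\subsection{Extrapolation}

\begin{lem}\label{lem:extra}
There is an absolute constant $C_1$ such that the following holds. Put $t_0=N^{-300}$, $t_j=t_0+j\varphi^{-1}$ and $u_l=t_0+l\varphi^{-C_1}$. For $\tau\in[N^{-9/10},1]$ and $s\in[0,s_*]$,
\[
\cP_\tau(s)=\sum_{j,l=1}^nc_jc_l\,\cP_\tau^{t_j,u_l}(s)+O(N^{-100}).
\]
\end{lem}

\begin{proof}
Write $f(t,u)=\cP_\tau^{t,u}(s)$. We can couple $M^{0,0}$ and $M^{t_0,t_0}$ so that their $\ell^1$ distance is at most $N^{-140}$, except with probability $O(N^{-200})$. Lemma \ref{lem:Phi}(iii) with $b=0$ gives $f(0,0)=f(t_0,t_0)+O(N^{-100})$.

We claim that for $t,u\in[t_0,1/4]$,
\begin{equation}\label{eq:tder}
|\partial_t^nf|\lesssim\Big(1+\frac{\varphi^C}{N(\tau+t)^2}\Big)^n,\qquad|\partial_u^nf|\lesssim\Big(\frac{\varphi^C}{(\tau+t)^2}\Big)^n .
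\end{equation}
Fix the point at which we differentiate, and let $b$ be half of its $t$-coordinate. Near this point $f=\ee\,\Phi_{\tau,s}(A,Y',G)$, where the entries of $Y'$ have the law of $\sqrt{1-t}\,\zeta_t+\sqrt{t-b}\,g$. The bounded function $\Phi_{\tau,s}$ does not depend on $(t,u)$.

The entry laws are mixtures of Gaussians of variance at least $t_0/4$. A derivative of such a law in its parameter, of order between $1$ and $n$, is a signed measure with three properties.
\begin{itemize}
\item Its total variation is bounded by a fixed power of $N$. Outside $[-\varphi,\varphi]$ it is smaller than any power of $N$, even with polynomial weights.
\item Its moments of each fixed order are $O(1)$.
\item Its moments of order $0,1,2,3$ vanish.
\end{itemize}
By the Leibniz rule, $\partial_t^nf$ is a sum, over $1\le l\le n$, of $O((kN)^l)$ terms. In each term, $l$ entries of $Y'$ are integrated against such signed measures, and all other variables against their own laws.

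Consider one term. By Lemma \ref{lem:Phi}(iii), w.o.p.\ in the other variables, the derivative bounds hold for all values in $[-\varphi,\varphi]$ of the $l$ chosen entries. Expand $\Phi_{\tau,s}$ in these entries around $0$ to a large fixed order. Since $\beta\le N^{-1/25}$, the remainder is as small a power of $N$ as we wish. So are the contributions of the tails and of the exceptional event. A monomial survives integration only if it has degree at least four in each of the $l$ entries. So the term is $O(\beta^{4l})$, where $\beta^4\le\varphi^CN^{-2}(\tau+t)^{-2}$. Summing gives the first bound in \eqref{eq:tder}. The second is proved in the same way, with $N^2$ entries in place of $kN$.

Now apply \eqref{eq:rich} in $t$, with $h=\varphi^{-1}$ and $u=t_0$. The error is at most a constant times
\[
\Big(\int_0^h\Big(1+\frac{\varphi^C}{N(\tau+a)^2}\Big)\dd a\Big)^n\le\Big(h+\frac{\varphi^C}{N\tau}\Big)^n\lesssim N^{-200}.
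\]
For each $t_j\ge\varphi^{-1}$, apply \eqref{eq:rich} in $u$ with $h=\varphi^{-C_1}$. The error is $O(\varphi^{(C+2-C_1)n})$, with $C$ from \eqref{eq:tder}. It suffices to take $C_1=C+3$.
\end{proof}

\subsection{A local limit estimate}

Here we allow both $k=1$ and $k=\lceil\varphi\rceil$. Fix an even Schwartz probability density whose Fourier transform is supported in $[-1,1]$. Let $\omega_0\in\rr^{k\times k}$ and $\omega_1,\omega_2,\ldots\in\rr^k$ have independent entries with this density, independent of $M$. For a parameter $\epsilon_0>0$ put
\begin{equation}\label{eq:tilde}
r:=\lfloor N^{3/4}\rfloor,\qquad\varrho:=\varphi N^{-9/8},\qquad\tilde Z:=Z+\epsilon_0\omega_0,\qquad\tilde g_i:=g_i+\varrho s_i\omega_i\quad(i\le r).
\end{equation}

\begin{lem}\label{lem:band}
There is a $c_*>0$ such that the following holds. Let $A$ satisfy Theorem \ref{thm:RV}(ii), with $s_1\ge N^{-3}$ and $s_r\le Cr$, and let $\epsilon_0\ge e^{-c_*N/k}$. Given $A$, let $\hat p(\Theta,\zeta)$ be the characteristic function of $(\tilde Z,\tilde g_1,\dots,\tilde g_r)$. It vanishes unless all entries of $\Theta$ are at most $1/\epsilon_0$ in absolute value and all entries of $\zeta$ are at most $N^5$. Moreover,
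\[
|\hat p(\Theta,\zeta)|\le\exp\big(-2c_*\min\{\|\Theta\|_{\rm HS}^2,N\}\big).
\]
\end{lem}

\begin{proof}
On the support of $\hat p$ we have $|\Theta_{ab}|\le1/\epsilon_0$ and $|\zeta_{ai}|\le1/(\varrho s_i)\le N^5$. The $a$th row of $Y$ is tested against $w=V\Theta_a+\sum_{i\le r}\zeta_{ai}v_i$, where $\Theta_a$ is the $a$th row of $\Theta$. We have
\[
\|Aw\|^2=\frac1N\sum_{i\le r}s_i^2\zeta_{ai}^2\le\min\Big\{\frac{s_r^2}N\|w\|^2,\ \frac r{\varrho^2N}\Big\}\le\min\big\{CN^{1/2}\|w\|^2,\ \varphi^{-2}N^2\big\}.
\]
So Corollary \ref{cor:arith} applies if $c_*$ is small. Now use $|\hat\xi|\le e^{-(1-|\hat\xi|^2)/2}$ and $\|w\|\ge\|\Theta_a\|$, and multiply over the rows.
\end{proof}

\subsection{Polynomial scales}

\begin{prop}\label{prop:poly}
For $N^{-40}\le s\le s_*/4$,
\[
\pp[\fs(M)\le s]=\sum_{j,l=1}^nc_jc_l\,\cP_0^{t_j,u_l}(s)+O(\varphi^CN^{-9/8}s).
\]
\end{prop}

\begin{proof}
Take $k=\lceil\varphi\rceil$ and $\epsilon_0=N^{-100}$. In the first two steps let $s\in[N^{-50},s_*/2]$. Define
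\[
\tilde S:=\frac IN+\sum_{i\le r}\frac{\tilde g_i\tilde g_i^T}{s_i^2-s^2}+\sum_{i>r}\frac I{s_i^2-s^2},\qquad
\tilde\cP_\tau(s):=\pp\big[\smin\big(\tilde S^{-1/2}(\tilde Z+\sqrt\tau W)\big)\le s\big].
\]
We restrict throughout to those $A$ which satisfy Theorem \ref{thm:RV}(ii) and the bounds on $s_i$ in Lemma \ref{lem:Phi}(i).

\emph{Step 1: comparison of $\tilde\cP$ and $\cP$.} Use the Hanson--Wright inequality for the terms $i>r$, and moment bounds for independent sums in the $\omega_i$ for the terms $i\le r$. They give, w.o.p.,
\[
\|\tilde S-S(s)\|\le\varphi^C\big(r^{-3/2}+\varrho+\varrho^2r\big)\le\varphi^CN^{-9/8}.
\]
Also $\|S(s)^{-1}\|\le\varphi^C$ and $\|\tilde Z-Z\|\le N^{-99}$. By \eqref{eq:schur} and the monotonicity noted after it, there is an $\epsilon=\varphi^CN^{-9/8}$ such that
\begin{equation}\label{eq:sand}
\cP_\tau((1-\epsilon)s)-N^{-100}\le\tilde\cP_\tau(s)\le\cP_\tau((1+\epsilon)s)+N^{-100}\qquad(0\le\tau\le1).
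\end{equation}

\emph{Step 2: extrapolation in $\tau$.} Let $\tau=N^{-9/10}$. We show that
\begin{equation}\label{eq:tauextra}
\tilde\cP_0(s)=\sum_{i=1}^nc_i\tilde\cP_{i\tau}(s)+O(N^{-100}).
\end{equation}
Condition on $A$. Let $p$ be the density of $(\tilde Z,\tilde g_1,\dots,\tilde g_r)$ on $\rr^d$, where $d=k(k+r)$. Let $\phi$ be the indicator of the set $\{\smin(\tilde S^{-1/2}\tilde Z)\le s\}\cap[-N,N]^d$. Up to a negligible error from the box, we must bound $\int\phi\,(1-e^{\tau\Delta/2})^np$, where $\Delta$ acts on the variable $\tilde Z$.

Put $\theta=N^{2/5}$. Let $Q_1,Q_2\subset\rr^{k\times k}$ be the centered cubes with half-sides $k^2\theta$ and $(k^2+1)\theta$. Define the de la Vall\'ee Poussin kernel $\cK$ by $\hat\cK=|Q_1|^{-1}\1_{Q_1}*\1_{Q_2}$. Then $0\le\hat\cK\le1$, and $\hat\cK(\Theta)=1$ for $\|\Theta\|_{\rm HS}\le\theta$. By Cauchy--Schwarz and Plancherel, $\|\cK\|_1\le(|Q_2|/|Q_1|)^{1/2}\le2$.

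Convolve with $\cK$ in the variable $\tilde Z$. By Lemma \ref{lem:band} and Fourier inversion,
\[
\|p-\cK*p\|_\infty\le N^{101d}\exp(-2c_*N^{4/5}).
\]
Since $\|\phi\|_1\le(2N)^d$ and $d\log N\ll N^{4/5}$, this part of $p$ is negligible. For the other part, Bernstein's inequality for band limited functions gives
\[
\|(1-e^{\tau\Delta/2})^n\cK*p\|_1\le\tau^n\|\Delta^n\cK\|_1\le2\,(9k^6\theta^2\tau)^n\le N^{-100}.
\]
This proves \eqref{eq:tauextra}.

\emph{Step 3: conclusion.} Let $\mathcal Q:=\sum_{j,l}c_jc_l\hat\cP^{t_j,u_l}$. It has the derivative bounds of Corollary \ref{cor:smooth}. By Lemma \ref{lem:extra}, $\cP_{i\tau}=\mathcal Q(i\tau,\cdot)+O(N^{-100})$ on $[0,s_*]$ for $1\le i\le n$. With \eqref{eq:sand} this gives $\tilde\cP_{i\tau}(s)=\mathcal Q(i\tau,s)+O(\varphi^C\epsilon s)$. Insert this in \eqref{eq:tauextra}, and apply \eqref{eq:rich} to $\mathcal Q(\cdot,s)$. We get
\[
\tilde\cP_0(s)=\mathcal Q(0,s)+O(\varphi^C\epsilon s).
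\]
By \eqref{eq:sand} at $\tau=0$, the number $\cP_0(s)$ lies between $\tilde\cP_0(s/(1+\epsilon))$ and $\tilde\cP_0(s/(1-\epsilon))$, up to $N^{-100}$. So it also equals $\mathcal Q(0,s)+O(\varphi^C\epsilon s)$.
\end{proof}

\section{Exponentially small scales}\label{sec:exp}

\begin{prop}\label{prop:exp}
There is a number $a_N$ such that for all $0\le s\le N^{-20}$,
\[
\pp[\fs(M)\le s]=a_Ns+O\big(\varphi^CN^{-9/8}s+e^{-cN}\big).
\]
\end{prop}

In this section $k=1$, so $Y$ is a single row, and $Z$ and the $g_i$ are scalars. For $s<s_1$, \eqref{eq:schur} says that $\fs(M)\le s$ if and only if
\begin{equation}\label{eq:secular}
|Z|\le s\chi_s,\qquad\text{where}\quad\chi_s^2:=\frac1N+\sum_i\frac{g_i^2}{s_i^2-s^2}.
\end{equation}
An event that holds w.o.p.\ can no longer be assumed, since $s$ may be smaller than its failure probability. The next lemma deals with this.

\begin{lem}\label{lem:neg}
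Let $A$ satisfy Theorem \ref{thm:RV}(ii) with $s_1>0$, and let $R\ge0$ be a polynomial in $Y$ of degree at most $d$. Then for all $a>0$,
\[
\ee_Y\big[R\,\1_{\{|Z|\le a\}}\big]\le C\,2^{d/2}\,\|R\|_{L^2}\,(a+e^{-cN}).
\]
\end{lem}

\begin{proof}
Let $\phi_j=\hat\xi(\theta V_j)$ and $q_j=1-|\phi_j|^2$. Expand
\[
e^{i\theta Z}=\prod_j\big(\phi_j+(e^{i\theta V_jY_j}-\phi_j)\big)
\]
according to the set $\mathcal I$ of indices at which the centered factor is chosen. The terms are orthogonal. The term indexed by $\mathcal I$ has squared norm $\prod_{j\in \mathcal I}q_j\prod_{j\notin \mathcal I}(1-q_j)$, and it is orthogonal to $R$ when $|\mathcal I|>d$. The total squared norm of the terms with $|\mathcal I|\le d$ is at most $2^d\prod_j(1-q_j/2)$. By Cauchy--Schwarz and Corollary \ref{cor:arith},
\[
|\ee_Y[Re^{i\theta Z}]|\le2^{d/2}\|R\|_{L^2}\,e^{-c\min\{\theta^2,N\}}\qquad(|\theta|\le e^{cN}).
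\]
We may assume that $a\ge e^{-cN}$. The claim follows from the Fej\'er majorant
$\1_{\{|Z|\le a\}}\le Ca\int_{-1/a}^{1/a}(1-a|\theta|)e^{i\theta Z}\dd\theta$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:exp}}

The number $a_N$ that we construct is $O(N^4)$. So by monotonicity we may assume that $s\ge e^{-c_*N/4}$. We may also discard events of exponentially small probability. In particular we assume that $A$ satisfies Theorem \ref{thm:RV}(ii), and we use that $\|Y\|\le C\sqrt N$ outside such an event.

\emph{Step 1: restricting $A$.} We have
\[
\pp[\fs(M)\le s\mid A]\le\min\{1,C\sqrt Ns/s_1\}+Ce^{-cN}.
\]
This is trivial if $s>s_1/2$. Otherwise $\chi_s\le C\sqrt N/s_1$, and we apply Lemma \ref{lem:neg} with $R=1$. Let $\mathcal E$ be the event that $s_1\ge N^{-3}$ and $s_i\asymp i$ for $i\ge\varphi$. Theorem \ref{thm:RV}(i) gives $\pp[s_1\le a]\le Ca^2+e^{-cN}$. With rigidity and interlacing, it follows that $\pp[\mathcal E^c]\lesssim N^{-6}$. So the contribution of $\mathcal E^c$ is at most
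\[
C\int_0^1\min\{N^{-6},Ns^2/a^2\}\dd a+Ce^{-cN}\lesssim N^{-5/2}s+e^{-cN}.
\]
From now on we condition on $A\in\mathcal E$.

\emph{Step 2: replacing $\chi_s$.} Use \eqref{eq:tilde} with $\epsilon_0=e^{-c_*N}$, and put
\[
\tilde\chi^2:=\frac1N+\sum_{i\le r}\frac{\tilde g_i^2}{s_i^2}+\sum_{i>r}\frac1{s_i^2}.
\]
Outside an exponentially small event we have $\chi_s\le N^4$, $|\chi_s-\chi_0|\le N^{-20}$, and $|\tilde Z-Z|\le e^{-c_*N/2}$. Let $\mathcal F$ be the event that
\[
\Big|\sum_{i>r}\frac{g_i^2-1}{s_i^2}\Big|\le\varphi N^{-9/8},\quad
\Big|\sum_{i\ge\varphi}\frac{g_i^2-1}{s_i^2}\Big|\le\varphi^{-5/4},\quad
\max_{1\le i\le r}|\omega_i|\le\varphi,\quad
\Big|\sum_{i\le r}\frac{\omega_ig_i}{s_i}\Big|\le\varphi\chi_0 .
\]
We claim that
\begin{equation}\label{eq:Fc}
\pp\big[\mathcal F^c\cap\{|Z|\le N^5s\}\big]\lesssim N^{-2}s+e^{-cN}.
\end{equation}
The first two conditions concern centered quadratic forms in $Y$, with Hilbert--Schmidt norms $O(N^{-9/8})$ and $O(\varphi^{-3/2})$. For these, apply Lemma \ref{lem:neg} with $R$ a high even power of the form, and use Markov's inequality. The last two conditions hold w.o.p.\ for each fixed $Y$, so for these we take $R=1$. This proves \eqref{eq:Fc}.

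On $\mathcal F$ we have $\chi_0^2\gtrsim1/\varphi$ and $|\chi_0^2-\tilde\chi^2|\le\varphi N^{-9/8}+2\varrho\varphi\chi_0+\varrho^2\varphi^2r$. Hence $|\chi_0-\tilde\chi|\le\epsilon:=\varphi^CN^{-9/8}$. Let $f_\pm(\tilde g):=(\tilde\chi\pm2\epsilon)\1_{\{\tilde\chi\le2N^4\}}$. On $\mathcal F$, and outside the exponentially small event,
\[
\{|\tilde Z|\le sf_-\}\subset\{|Z|\le s\chi_s\}\subset\{|\tilde Z|\le sf_+\}.
\]
Outside the exponentially small event, each of these three events implies $|Z|\le N^5s$. By \eqref{eq:secular} and \eqref{eq:Fc}, $\pp[\fs(M)\le s\mid A]$ therefore lies between the two numbers $\pp[|\tilde Z|\le sf_\pm]$, up to $O(N^{-2}s+e^{-cN})$.

\emph{Step 3: linearity.} Let $\cK(a)=\sqrt N\cK_0(\sqrt Na)$, where $\cK_0$ is an even Schwartz function whose Fourier transform equals $1$ on $[-1,1]$. Let $p$ be the density of $(\tilde Z,\tilde g)$, and convolve with $\cK$ in the first variable. Lemma \ref{lem:band} gives
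\[
\|p-\cK*p\|_\infty\le e^{c_*N}N^{Cr}e^{-2c_*N}.
\]
The set $\{\tilde\chi\le2N^4\}$ has volume at most $N^{Cr}=e^{o(N)}$. Since $\|\cK'\|_\infty\lesssim N$, we get
\[
\pp[|\tilde Z|\le sf_\pm]=\ee\int_{|a|\le sf_\pm(\tilde g)}\cK(a-\tilde Z)\dd a+O(e^{-cN})=2s\,\ee\big[f_\pm\cK(\tilde Z)\big]+O(N^9s^2+e^{-cN}).
\]
By Lemma \ref{lem:band}, $\tilde Z$ has a bounded density, so $\ee|\cK(\tilde Z)|\lesssim1$. Hence
\[
\pp[\fs(M)\le s\mid A]=2s\,\ee\big[\tilde\chi\,\1_{\{\tilde\chi\le2N^4\}}\cK(\tilde Z)\,\big|\,A\big]+O(\epsilon s+e^{-cN}).
\]
The conditional expectation does not depend on $s$. Averaging over the $A$ that we have kept completes the proof.\qed

\section{Quantitative hard edge universality}

\subsection{Proof of Theorem \ref{thm:main}}

We may assume that $N$ is large. For $s\ge s_*/4$, the quantities $\pp[\fs(M)>s]$, $1-F(s)$ and $sF'(s)$ are all smaller than any power of $N$, the first by rigidity.

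For $N^{-20}\le s\le s_*/4$, combine Propositions \ref{prop:poly} and \ref{prop:div}. Since $\kappa$ is smooth, \eqref{eq:rich} gives $\sum_lc_l\kappa(u_l)=\kappa_4+O(N^{-100})$. Therefore
\begin{equation}\label{eq:final}
\pp[\fs(M)\le s]=F(s)+\frac{2\kappa_4-1}{4N}sF'(s)+O(\varphi^CN^{-61/60}s).
\end{equation}
As $s\lesssim\varphi$, the error is $O(N^{-1-1/100}\min\{s,1\})$.

Finally, compare \eqref{eq:final} with Proposition \ref{prop:exp} at $s=N^{-20}$. This gives
\[
a_N=1+\frac{2\kappa_4-1}{4N}+O(N^{-1-1/100}).
\]
Both $F(s)$ and $sF'(s)$ equal $s+O(s^3)$, so Proposition \ref{prop:exp} gives the theorem for $s\le N^{-20}$.\qed

\subsection{Proof of Corollary \ref{cor:ST}}

Suppose that $\ee\xi^4<7/2$, that is, $2\kappa_4-1<0$. Only $s\le1$ matters. There $F'(s)=(1+s)e^{-s-s^2/2}$ lies in $[2/5,1]$, so $F(s)\le s$. For large $N$, Theorem \ref{thm:main} gives
\[
\pp[\fs(M)\le s]\le s\Big(1-\frac{1-2\kappa_4}{10N}+\frac C{N^{1+1/100}}\Big)+Ce^{-cN}\le s+e^{-cN/2}.
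\]
For each of the finitely many remaining $N$, the matrix is invertible with positive probability, because $\ee(\det M)^2=N!$. So $\sup_s(\pp[\fs(M)\le s]-s)<1$. Taking $\alpha$ close enough to $1$ covers all $N$.

If $\ee\xi^4>7/2$, take $s=1/N$. Theorem \ref{thm:main} gives $\pp[\fs(M)\le s]-s=(2\kappa_4-1+o(1))/(4N^2)$. This exceeds $\alpha^N$ for large $N$.\qed

\appendix

\section{Proof of Lemma \ref{lem:gauss}}

By \cite{Ed}, the density of $\smin(M^G)^2$ at $a$ is proportional to $a^{-1/2}e^{-Na/2}\,U(\frac{N-1}2,-\frac12,\frac a2)$, where $U$ is Tricomi's function. By the integral representation of $U$, the density of $\fs(M^G)$ is proportional to
\[
e^{-s^2/2}\int_0^\infty e^{-s^2/(2u)}\,u^{1/2}\,(1+u/N)^{-(N+2)/2}\dd u .
\]
We have $(1+u/N)^{-(N+2)/2}=e^{-u/2}\big(1+(u^2/4-u)/N\big)+O(N^{-2})$ in $L^1(u^{1/2}\mathrm du)$. For $j=1,2,3$, the integral $(2\pi)^{-1/2}\int_0^\infty e^{-s^2/(2u)-u/2}u^{j-1/2}\dd u$ equals $e^{-s}$ times
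\[
1+s,\qquad3+3s+s^2,\qquad15+15s+6s^2+s^3,
\]
respectively. So, up to an error $O(N^{-2}e^{-s^2/2})$, the density is proportional to
\[
e^{-s-s^2/2}\Big(1+s+\frac{3+3s+2s^2+s^3}{4N}\Big)=\Big(1+\frac1N\Big)F'(s)-\frac1{4N}\big(sF'(s)\big)' .
\]
Normalize and integrate.\qed

\section{Proof of Lemma \ref{lem:shift}}

Let $|\zeta|=1-1/K$ and $z=\zeta+1/\zeta$. Then $m_{\rm sc}(z)=-\zeta$ and $\operatorname{dist}(z,[-2,2])\ge K^{-2}$. All matrices below have norm at most $2+N^{-1/3}$ w.o.p. Since $|\Xi|\le\varphi^C$, exceptional events do not contribute. The generating function of the $\sT_m$ gives
\begin{equation}\label{eq:gen}
\log\det\big(\zeta(z-\mathcal H)\big)=-2N\sum_{m\text{ even}}L_m\zeta^m .
\end{equation}

Replace the entries of $M$ by Gaussians one at a time. Let $(a,b)$ be the position in $\mathcal H$ of the current entry, and let $\cG=\cG(z)$ be the resolvent with that entry set to zero. By Theorem \ref{thm:ll} and the resolvent identity, $\cG-m_{\rm sc}I$ has entries $O(\varphi^CN^{-1/2})$ w.o.p. For $|\operatorname{Im}z|<N^{-1/2}$ we also use that $\cG$ is $\varphi^C$-Lipschitz in $z$. Inserting the value $h$ at $(a,b)$ and $(b,a)$ changes \eqref{eq:gen} by
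\[
\log\big((1+h\cG_{ab})^2-h^2\cG_{aa}\cG_{bb}\big).
\]
Expand in $h$. The terms of order one and two have the same expectation for the two entry laws. The coefficient of $h^3$ is $2\zeta^2\cG_{ab}+O(\varphi^CN^{-1})$. The coefficient of $h^4$ is $-\zeta^4/2+O(\varphi^CN^{-1/2})$. The remainder is $O(\varphi^CN^{-5/2})$.

Let $h_a,h_b$ be columns $a,b$ of the matrix with the indices $a,b$ removed, and let $\cG^{(ab)}$ be the resolvent of the corresponding minor. Schur's formula gives
\[
\cG_{ab}=(\cG_{aa}\cG_{bb}-\cG_{ab}^2)\,h_a^T\cG^{(ab)}h_b=\zeta^2\,h_a^T\cG^{(ab)}h_b+O(\varphi^CN^{-1}).
\]
The bilinear form is centered given the minor. So the expected cubic term is $O(\varphi^CN^{-5/2})$.

Now extract the coefficient of $\zeta^m$, for $m\le K$, by Cauchy's formula, noting that $|\zeta|^{-m}\lesssim1$. Sum over the $N^2$ entries. The expectations of $L_m$, with the cutoff in \eqref{eq:Xi}, differ for $M$ and $M^G$ by
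\[
\frac{\bar\kappa}{4N}\,\delta_{m4}+O(\varphi^CN^{-3/2}).
\]
Since $\sU_4(a)=a^3-2a$ has $\sU_4'(0)=-2$, the lemma follows.\qed

\begin{thebibliography}{99}
\bibitem{AEK} O. Ajanki, L. Erd\H os and T. Kr\"uger. Local semicircle law with imprimitive variance matrix. \emph{Electron. Commun. Probab.} 19, 2014.
\bibitem{BEKYY} A. Bloemendal, L. Erd\H os, A. Knowles, H.-T. Yau and J. Yin. Isotropic local laws for sample covariance and generalized Wigner matrices. \emph{Electron. J. Probab.} 19, 2014.
\bibitem{Bor} F. Bornemann. A note on the expansion of the smallest eigenvalue distribution of the LUE at the hard edge. \emph{Ann. Appl. Probab.} 26, 2016.
\bibitem{Bou} P. Bourgade. Extreme gaps between eigenvalues of Wigner matrices. \emph{J. Eur. Math. Soc.} 24, 2022.
\bibitem{BEYY} P. Bourgade, L. Erd\H os, H.-T. Yau and J. Yin. Fixed energy universality for generalized Wigner matrices. \emph{Comm. Pure Appl. Math.} 69, 2016.
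\bibitem{Bru} M.-F. Bru. Diffusions of perturbed principal component analysis. \emph{J. Multivariate Anal.} 29, 1989.
\bibitem{CJMS} M. Campos, M. Jenssen, M. Michelen and J. Sahasrabudhe. The least singular value of a random symmetric matrix. \emph{Forum Math. Pi} 12, 2024.
\bibitem{CeL} E. C\'epa and D. L\'epingle. Diffusing particles with electrostatic repulsion. \emph{Probab. Theory Related Fields} 107, 1997.
\bibitem{CheL} Z. Che and P. Lopatto. Universality of the least singular value for sparse random matrices. \emph{Electron. J. Probab.} 24, 2019.
\bibitem{ChenLi} X. Chen and S. Li. Low-degree hardness rules out eigenvalue tests but not eigenvector tests. arXiv:2611.34728, 2026.
\bibitem{Ed} A. Edelman. Eigenvalues and condition numbers of random matrices. \emph{SIAM J. Matrix Anal. Appl.} 9, 1988.
\bibitem{EGP} A. Edelman, A. Guionnet and S. P\'ech\'e. Beyond universality in random matrix theory. \emph{Ann. Appl. Probab.} 26, 2016.
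\bibitem{EPRSY} L. Erd\H os, S. P\'ech\'e, J. Ram\'irez, B. Schlein and H.-T. Yau. Bulk universality for Wigner matrices. \emph{Comm. Pure Appl. Math.} 63, 2010.
\bibitem{FT} P. Forrester and A. Trinh. Finite-size corrections at the hard edge for the Laguerre $\beta$ ensemble. \emph{Stud. Appl. Math.} 143, 2019.
\bibitem{GM} P. Graczyk and J. Ma\l ecki. Strong solutions of non-colliding particle systems. \emph{Electron. J. Probab.} 19, 2014.
\bibitem{HL} J. Huang and B. Landon. Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials. \emph{Probab. Theory Related Fields} 175, 2019.
\bibitem{LSY} B. Landon, P. Sosoe and H.-T. Yau. Fixed energy universality of Dyson Brownian motion. \emph{Adv. Math.} 346, 2019.
\bibitem{LX} B. Landon and T. Xian. Edge homogenization of Dyson Brownian motion and applications. arXiv preprint, 2025.
\bibitem{RV08} M. Rudelson and R. Vershynin. The Littlewood--Offord problem and invertibility of random matrices. \emph{Adv. Math.} 218, 2008.
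\bibitem{RV09} M. Rudelson and R. Vershynin. Smallest singular value of a random rectangular matrix. \emph{Comm. Pure Appl. Math.} 62, 2009.
\bibitem{RV13} M. Rudelson and R. Vershynin. Hanson--Wright inequality and sub-gaussian concentration. \emph{Electron. Commun. Probab.} 18, 2013.
\bibitem{SSS} A. Sah, J. Sahasrabudhe and M. Sawhney. On the Spielman--Teng conjecture. \emph{Geom. Funct. Anal.} 35, 2025.
\bibitem{ST} D. Spielman and S.-H. Teng. Smoothed analysis of algorithms. In \emph{Proceedings of the International Congress of Mathematicians}, Vol.~I, Beijing, 2002.
\bibitem{TV} T. Tao and V. Vu. Random matrices: the distribution of the smallest singular values. \emph{Geom. Funct. Anal.} 20, 2010.
\bibitem{W} H. Wang. Optimal smoothed analysis and quantitative universality for the smallest singular value of random matrices. arXiv:2211.03975, 2022.
\bibitem{Zh} A. Zhang. Quantitative gap universality for Wigner matrices. arXiv:2507.20442, 2025.
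\end{thebibliography}

\end{document}
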